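\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\s}{\mathsf{s}}
\newcommand{\ts}{\tilde{\mathsf{s}}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}[Lemma]{Proposition}

\begin{document}
\title{The OSV formula for local curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Ooguri-Strominger-Vafa formula for local curves is proven at large radius, in every genus and for every $\theta$-angle, with a relative error exponentially small in the rank of the gauge group. The estimates are uniform in the degree of the normal bundle and include ordinary Yang-Mills theory as a limit. In particular, for spheres of large area, the Gross-Taylor series converges genus by genus and is the asymptotic expansion of the Yang-Mills free energy.
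\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}
Let $\Sigma$ be a compact Riemann surface of genus $g$. Gross and Taylor \cite{GT} proposed that the large $N$ expansion of Yang-Mills theory on $\Sigma$ is a sum over branched covers of $\Sigma$, see also \cite{CMR}.

The proposal has a deformation attached to the Calabi-Yau 3-fold
$$X=L_1\oplus L_2\rightarrow \Sigma, \qquad \deg L_1=p+2g-2,\quad \deg L_2=-p.$$
Ooguri, Strominger, and Vafa \cite{OSV} conjectured that, for large charges, the black hole partition function of a Calabi-Yau 3-fold is the squared modulus of its topological string partition function. For $X$, the former is identified in \cite{V,AOSV} with the partition function of $q$-deformed $U(N)$ Yang-Mills theory on $\Sigma$. Aganagic, Ooguri, Saulina, and Vafa \cite{AOSV} found the precise form which the conjecture takes for $X$. We call it the {\em OSV formula for local curves}.

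Both dualities were derived by expanding in the degree of the cover and then letting $N\to\infty$ term by term. On the sphere, the term of degree $d$ has size $N^{2d}$, so the exchange of limits is not a formality. For small area it gives the wrong answer, because of the phase transition found in \cite{DK} and, in the deformed theory, in \cite{ABMS,CCG,JM}. When $\theta\neq 0$, the Yang-Mills sum also has cancellations of exponential order $N^2$.

We prove both dualities for large area. For undeformed theories in positive genus, asymptotic expansions were obtained by Lemoine and Ma\"{\i}da \cite{LeM} on the torus, and by Magee \cite{Mag} for $g\geq 2$ at zero area. Novak \cite{N2} relates the Gross-Taylor coefficients to Hurwitz theory. On the sphere, the leading order of the undeformed free energy is known at $\theta=0$ \cite{BS,LM}, and finer asymptotics of the associated orthogonal polynomials are in \cite{LW}. Convergence of the planar string series was studied in \cite{Tay}. To our knowledge, the string series on the sphere had not been shown to give the asymptotic expansion of either gauge theory.

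Our area threshold is an absolute constant. We do not determine its best value, and we make no claim near the phase transition.

\subsection{Definitions}
\subsubsection{Gauge theory}
Let $\chi=2-2g$. Throughout the paper,
$$p\in[3,\infty] \ \text{ if } g=0, \qquad p\in[1,\infty]\ \text{ if } g\geq 1.$$
The value $p=\infty$ gives ordinary Yang-Mills theory. Let $A>0$ be the area, and set
$$\ep=\frac AN, \qquad \s(x)=2p\sinh\frac{x}{2p}\,,$$
with $\s(x)=x$ for $p=\infty$. In the notation of \cite{AOSV}, the string coupling is $g_s=\ep/p$ and $q=e^{-g_s}$.

An irreducible representation of $U(N)$ is given by integers $R_1\geq\dots\geq R_N$. With $\rho_i=\frac{N+1}2-i$, let
$$\dim_qR=\prod_{i<j}\frac{\s(\ep(R_i-R_j+j-i))}{\s(\ep(j-i))},$$
$$C_1(R)=\sum_i R_i,\qquad C_2(R)=\sum_iR_i(R_i+2\rho_i).$$
For $\theta\in\mathbb{R}$, the Yang-Mills partition function is
$$Z_N=\sum_R(\dim_qR)^{\chi}\,e^{-\ep C_2(R)/2+i\theta C_1(R)}.$$
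The normalization in \cite{AOSV} differs by an explicit factor independent of $R$.

\subsubsection{String series}
For a box $\square$ of a partition $\lambda$, let $c_\square$ and $h_\square$ be the content and the hook length. Let $c(\lambda)$ be the sum of the contents. Define
$$\Omega(x)=\frac{\s(x-\ep)\,\s(x+\ep)}{\s(x)^2}=1-\frac{\s(\ep)^2}{\s(x)^2}\,,$$
$$\dd(\lambda,\mu)=\prod_{\square\in\lambda\sqcup\mu}\frac{\s(A+\ep c_\square)}{\s(\ep h_\square)}\prod_{\square\in\lambda,\ \square'\in\mu}\Omega(A+\ep c_\square+\ep c_{\square'}).$$
The {\em string series} is the formal sum over all pairs of partitions
\begin{equation}\label{string}
\cZ(u,v)=\sum_{\lambda,\mu}u^{|\lambda|}v^{|\mu|}\,\dd(\lambda,\mu)^\chi\,e^{-\ep c(\lambda)-\ep c(\mu)}.
\end{equation}
For $p=\infty$, it is the coupled sum of Gross and Taylor. We write
$$\log\cZ=\sum_{i,j}F_{ij}\,u^iv^j,\qquad F^{\leq M}(u,v)=\sum_{i+j\leq M}F_{ij}\,u^iv^j.$$
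For fixed $A$, the coefficients $F_{ij}=F_{ji}$ are meromorphic functions of $\ep$ and are real for real $\ep$.

\subsubsection{Local curves}
Let $p$ be an integer. We recall how \eqref{string} is expressed in terms of $X$. The expression is not used in the proofs.

Set $a=e^{-A/p}$ and $\{k\}=q^{-k/2}-q^{k/2}$. Let $s_\nu(\lambda)$ be the Schur function with the $k$th power sum specialized to $\{k\}^{-1}+\{k\}\sum_{\square\in\lambda}q^{kc_\square}$. For a list $\vec\nu$ of $|\chi|$ partitions, let
$$Z^{top}_{\vec\nu}(u)=\sum_\lambda u^{|\lambda|}\,q^{(p+g-1)c(\lambda)}\prod_{\square\in\lambda}\{h_\square\}^{2g-2}\prod_is_{\nu^i}(\lambda).$$
If all $\nu^i$ are empty, this is the Gromov-Witten partition function of $X$ computed by Bryan and Pandharipande \cite{BP}, up to the sign of $u$. The general case includes the ghost branes of \cite{AOSV}. Expanding $\log\dd(\lambda,\mu)$ in $a$ and applying the Cauchy identities gives
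$$\cZ(u,v)=\exp\Big(\chi\sum_{k>0}\frac{a^k}{k\{k\}^2}\Big)\sum_{\vec\nu}(\pm a)^{|\vec\nu|}\,Z^{top}_{\vec\nu}(a^{g-1}u)\,Z^{top}_{\vec\nu^*}(a^{g-1}v).$$
For $g\geq1$, the sign is $+$ and $\vec\nu^*=\vec\nu$. For $g=0$, the sign is $-$ and $\vec\nu^*$ is the list of transposes.

The series will be evaluated near $(u,v)=(Q,\overline Q)$, where
$$Q=e^{-A/2+i\theta}.$$
Then $a^{g-1}Q=e^{-T}$ for the attractor value $T=\frac12(p+2g-2)Ng_s-i\theta$ of the K\"ahler parameter. The excluded cases $g=0$, $p\leq2$ have $\operatorname{Re}T\leq0$, and so have no large radius regime.

\subsection{Gauge/string correspondence}
There are positive absolute constants $\delta,\kappa,\varrho,A_0$ for which the following three Theorems hold. We always assume
$$A\geq A_0,\qquad 0<\ep\leq\delta,\qquad M=\lfloor\delta/\ep\rfloor .$$

The main result is the OSV formula, with the free energy truncated at degree $M$.

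\begin{Theorem}\label{main}
For every $\theta\in\mathbb R$,
$$Z_N=\big(1+O(e^{-\kappa N})\big)\sum_{|l|\leq M}e^{-Al^2/2+iNl\theta}\,\exp F^{\leq M}\big(Qe^{-\ep l},\overline Qe^{\ep l}\big).$$
The implied constant is absolute.
\end{Theorem}

The truncated free energy has a genus expansion. Let
$$\sigma=\s(A)^2\ \text{ if } g=0,\qquad \sigma=1\ \text{ if } g\geq1.$$

\begin{Theorem}\label{genus}
We have $\log\cZ=\sum_{\gamma\geq0}\ep^{2\gamma-2}F_\gamma(u,v)$ as formal series. All the $F_\gamma$ converge for $|u|,|v|\leq\varrho/\sigma$, a polydisc which contains the points appearing in Theorem \ref{main}. On this polydisc, for every $k\geq 0$,
$$\Big|F^{\leq M}-\sum_{\gamma<k}\ep^{2\gamma-2}F_\gamma\Big|\leq2\,(2k)!\,\delta^{-2k}\,\ep^{2k-2}.$$
\end{Theorem}

At $\theta=0$, the sum over $l$ can be expanded as well. Define power series $\mathcal F_\gamma(u)$ by the formal identity
\begin{equation}\label{gt}
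\log\sum_{l\in\Z}u^{l^2}\cZ(ue^{-\ep l},ue^{\ep l})=\sum_{\gamma\geq0}\ep^{2\gamma-2}\mathcal F_\gamma(u).
\end{equation}
For $p=\infty$ and $u=e^{-A/2}$, the right side is the Gross-Taylor series of $U(N)$.

\begin{Theorem}\label{grosstaylor}
Let $\theta=0$, and fix $A\geq A_0$. Every $\mathcal F_\gamma$ converges at $e^{-A/2}$. For every $k$, as $N\to\infty$,
$$\log Z_N=\sum_{\gamma<k}\Big(\frac AN\Big)^{2\gamma-2}\mathcal F_\gamma(e^{-A/2})+O(N^{2-2k}).$$
\end{Theorem}

\subsection{Method}
In positive genus, the Theorems follow from direct estimates. Most of the paper concerns the sphere.

The first step is to bound the coefficients of $\log\cZ$ up to degree $M$. We use Nekrasov's loop equation \cite{Nek}, which was developed for discrete particle systems in \cite{BGG}. The equation is iterated in the manner of the Kirkwood-Salsburg equations \cite{Ru}.

The second step is to show that a finite $N$ partition function has no zeros in a disc independent of $N$. The use of zero-free regions to pass from formal to actual large $N$ expansions appears in the work of Goulden, Guay-Paquet, and Novak on unitary integrals \cite{GGN,N1}. The difficulty is that the partition function has size $e^{O(N^2)}$, while only about $N$ Taylor coefficients of its logarithm are under control. We write it as the determinant of a matrix of norm $e^{O(N)}$. For such a matrix, about $N$ Taylor coefficients of the inverse are enough to prove invertibility by the Schwarz lemma. The argument uses no positivity, and so applies for all $\theta$.

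\subsection{Conventions}
The letter $C$ denotes an absolute constant which may change from line to line. The constant $\delta\leq\frac1{16}$ is fixed in Section \ref{loop}. The constant $A_0\geq10$ is chosen last, and no other constant depends on it.

For $x>0$, write $\s(x)=e^{x/2p}\,\ts(x)$. The function $\ts$ is increasing and subadditive, and
\begin{equation}\label{ts}
\frac x{1+x}\leq\ts(x)\leq x.
\end{equation}
Hence the number
\begin{equation}\label{zzero}
z_0=\sigma e^{-A/2}\leq A^2e^{-A/6}
\end{equation}
is as small as we wish.

For $p\geq3$, the function $x/\s(x)$ is bounded by $C$ on $|x|\leq4$. The functions $1/\s$ and $\s'/\s$ are bounded by $C$ on the region
\begin{equation}\label{region}
|x|\geq\tfrac12,\qquad|\operatorname{Im}x|\leq7.
\end{equation}
We will also use the addition formula
\begin{equation}\label{add}
\s(x+y)=\s(x)\s'(y)+\s'(x)\s(y).
\end{equation}

\section{Composite representations}

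\subsection{Weights}
Let $\lambda,\mu$ be partitions with $\ell(\lambda)+\ell(\mu)<N$, and let $l\in\Z$. Denote by $R(l,\lambda,\mu)$ the highest weight
$$(l+\lambda_1,\ l+\lambda_2,\ \dots,\ l,\ \dots,\ l-\mu_2,\ l-\mu_1).$$

\begin{Lemma}\label{comp}
For $R=R(l,\lambda,\mu)$, we have $\dim_qR=\dd(\lambda,\mu)$ and
\begin{align*}
C_1(R)&=Nl+|\lambda|-|\mu|,\\
C_2(R)&=Nl^2+N(|\lambda|+|\mu|)+2l(|\lambda|-|\mu|)+2c(\lambda)+2c(\mu).
\end{align*}
\end{Lemma}

\begin{proof}
The formulas for $C_1$ and $C_2$ are immediate. If one partition is empty, the first claim is the hook-content formula. In general, $\dim_qR$ is the product of the two hook-content expressions and
$$\prod_{i\leq\ell(\lambda),\ j\leq\ell(\mu)}\frac{\s(\ep(n_{ij}+\lambda_i+\mu_j))\,\s(\ep n_{ij})}{\s(\ep(n_{ij}+\lambda_i))\,\s(\ep(n_{ij}+\mu_j))},\qquad n_{ij}=N+1-i-j.$$
The product of $\Omega(A+\ep c_\square+\ep c_{\square'})$ over row $i$ of $\lambda$ and row $j$ of $\mu$ telescopes to the $(i,j)$ factor.
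\end{proof}

Let $n_0=\lceil N/2\rceil$. Call $(\lambda,\mu)$ {\em admissible} if $\ell(\lambda)\leq n_0-1$ and $\ell(\mu)\leq N-n_0$. Every $R$ is uniquely of the form $R(l,\lambda,\mu)$ with $(\lambda,\mu)$ admissible, namely for $l=R_{n_0}$. Let $\cZ_N$ be the sum \eqref{string} restricted to admissible pairs. By Lemma \ref{comp},
\begin{equation}\label{exact}
Z_N=\sum_{l\in\Z}e^{-Al^2/2+iNl\theta}\,\cZ_N(Qe^{-\ep l},\overline Qe^{\ep l}).
\end{equation}

\subsection{Large charges}

\begin{Lemma}\label{tail}
The $l$th term of \eqref{exact} has modulus at most $e^{C/\ep^2}e^{-Al^2/4}$.
\end{Lemma}

\begin{proof}
Let $R=R(l,\lambda,\mu)$ with $(\lambda,\mu)$ admissible. Set $d=|\lambda|+|\mu|$ and $b=\sum_i\rho_iR_i$. At least $N/2$ of the $R_i$ have modulus at least $|l|$, so
$$e^{-\ep C_2(R)/2}\leq e^{-Al^2/4}e^{-\ep b}.$$
A column of height $k\leq N/2$ in $\lambda$ or $\mu$ contributes $k(N-k)/2$ to $b$. Hence $b\geq Nd/4$. Since $\dim_qR\geq1$, the Lemma follows for $\chi\leq0$.

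Let $\chi=2$. The factors $\Omega$ in $\dd(\lambda,\mu)$ lie in $[0,1]$, and
$$\sum_{\square\in\lambda\sqcup\mu}(N+c_\square-h_\square)=2b.$$
Reversing each row matches every content $c$ with a hook length $h>c$. For such a pair, $\ts(A+\ep c)\leq A+\ts(\ep h)$. By \eqref{ts},
$$\dd(\lambda,\mu)\leq e^{\ep b/p}\prod_{\square}2A\Big(1+\frac1{\ep h_\square}\Big).$$
As $p\geq3$, we obtain
$$\dd(\lambda,\mu)^2e^{-\ep b}\leq x^d\prod_\square\Big(1+\frac1{\ep^2h_\square^2}\Big),\qquad x=8A^2e^{-A/12}\leq\tfrac12.$$
Now sum over $\lambda$ and $\mu$ using the Nekrasov-Okounkov formula \cite{NO},
$$\sum_\lambda x^{|\lambda|}\prod_{\square\in\lambda}\Big(1+\frac w{h_\square^2}\Big)=\prod_{k\geq1}(1-x^k)^{-1-w},$$
with $w=\ep^{-2}$.
\end{proof}

\section{Loop equations}\label{loop}

\subsection{Summary}
In this Section, $\ep$ is a small nonzero {\em complex} number, unrelated to $A\geq10$. For $p\geq3$ and holomorphic functions $r_\pm$ on $|x|<2$, define
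\begin{multline*}
\cZ[r_+,r_-](u,v)=\sum_{\lambda,\mu}u^{|\lambda|}v^{|\mu|}\prod_{\square\in\lambda}\frac{r_+(\ep c_\square)}{\s(\ep h_\square)^2}\prod_{\square'\in\mu}\frac{r_-(\ep c_{\square'})}{\s(\ep h_{\square'})^2}\\
\cdot\prod_{\square,\square'}\Omega(A+\ep c_\square+\ep c_{\square'})^2 .
\end{multline*}
Only terms of degree at most $\frac1{8|\ep|}$ will be used. Let $F_{ij}[r_+,r_-]$ be the coefficients of the logarithm. For $g=0$,
\begin{equation}\label{rdef}
\cZ(u,v)=\cZ[r,r](\sigma u,\sigma v),\qquad r(x)=e^{-x}\frac{\s(A+x)^2}{\s(A)^2}\,,
\end{equation}
and $|r|\leq C$ by \eqref{add}.

\begin{Proposition}\label{coef}
There are absolute constants $\delta_0\leq\frac18$ and $K$ such that, for $1\leq d\leq\delta_0/|\ep|$, the following bounds hold.
\begin{enumerate}
\item[(i)] If $|r_\pm|\leq B$, then $\sum_{i+j=d}|F_{ij}[r_+,r_-]|\leq|\ep|^{-2}(KB)^d$.
\item[(ii)] In every genus, $\sum_{i+j=d}|F_{ij}|\leq|\ep|^{-2}(K\sigma)^d$.
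\end{enumerate}
\end{Proposition}

We set $\delta=\delta_0/2$. By homogeneity, we may assume $B=1$ in the proof.

\subsection{Adding a box}
Let $H_\lambda=\prod_{\square\in\lambda}\s(\ep h_\square)$, and define
$$y_\lambda(x)=\prod_{\square\in\lambda}\Omega(x-\ep c_\square),\qquad Y_\lambda(x)=\s(x)\,y_\lambda(x).$$
After cancellation,
$$Y_\lambda(x)=\frac{\prod_{\square\text{ addable}}\s(x-\ep c_\square)}{\prod_{\square\text{ removable}}\s(x-\ep c_\square)}\,.$$
The function $Y_\lambda-\s$ tends to $0$ as $\operatorname{Re}x\to\pm\infty$. It is antiperiodic under $x\mapsto x+2\pi ip$, or rational if $p=\infty$. Comparing poles gives
\begin{equation}\label{pf}
y_\lambda(x)-1=\frac1{\s(x)}\sum_{\square\text{ removable}}\frac{\Res_{\ep c_\square}Y_\lambda}{\s(x-\ep c_\square)}\,.
\end{equation}

Let $\Lambda$ be obtained from $\lambda$ by adding a box of content $c$. The hook lengths in its row and column telescope to Kerov's formula \cite{Ker},
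$$\Res_{\ep c}\frac1{Y_\lambda}=\s(\ep)\frac{H_\lambda}{H_\Lambda}\,.$$
Since $Y_\Lambda(x)=Y_\lambda(x)\,\Omega(x-\ep c)$, the residue of $Y_\Lambda$ at $\ep c$ is $-\s(\ep)^2Y_\lambda'(\ep c)$. Therefore
\begin{equation}\label{swap}
\frac1{H_\Lambda^2}\Res_{\ep c}Y_\Lambda=-\frac1{H_\lambda^2}\Res_{\ep c}\frac1{Y_\lambda}\,.
\end{equation}

\subsection{Contours}
Let $\Delta\geq4$ be an absolute constant, to be fixed below. Set
$$\delta_0=\frac1{2\Delta},\qquad M_0=\lfloor\delta_0/|\ep|\rfloor,\qquad R_i=1-\Delta i|\ep|\quad(1\leq i\leq M_0).$$
The radii $R_i$ decrease and lie in $[\frac12,1]$. If $|\lambda|\leq M_0$, the zeros and poles of $Y_\lambda$ in the unit disc lie in $|x|\leq\frac14$.

We give Laurent series in $x_1,\dots,x_n$ the submultiplicative norm
$$\Big\|\sum f_kx_1^{k_1}\cdots x_n^{k_n}\Big\|=\sum|f_k|\,R_1^{k_1}\cdots R_n^{k_n}.$$
A holomorphic function of at most two variables, bounded by $1$ on the polydisc of radius $2$, has norm at most $4$.

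A {\em monomial of level $n$} is a product of factors $y_\lambda(\phi)^{\pm1}$ and $y_\mu(\phi)^{\pm1}$, where each argument $\phi$ is one of the following:
$$x_i,\qquad -A-x_i,\qquad\text{a constant with }3\leq|\phi|\leq5.$$
Here $i\leq n$. We require that each $x_i$ occurs in at most 3 factors, and that at most 2 factors have constant arguments. Factors are counted with multiplicity.

Let $n<M_0$ and $x=x_{n+1}$. For a monomial $\cO$ of level $n$, let
$$P_\cO(x)=\prod\Omega(\phi-x)^{\pm1},$$
where the product is over the factors $y_\lambda(\phi)^{\pm1}$ of $\cO$. Adding a box of content $c$ to $\lambda$ multiplies $\cO$ by $P_\cO(\ep c)$. For an argument $\phi$ as above, let
$$\mathcal K_\phi f=\frac1{2\pi i}\oint_{|x|=R_{n+1}}\frac{f\,dx}{\s(\phi)\,\s(\phi-x)\,\s(x)}\,.$$

\begin{Lemma}\label{norms}
For a suitable $\Delta$, we have $\|P_\cO\|\leq C$ and $\|\mathcal K_\phi f\|\leq C\|f\|$.
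\end{Lemma}

\begin{proof}
The norm of $(x_i-x)^{-2}$ is $(R_i-R_{n+1})^{-2}$. Hence, for $\phi=x_i$,
$$\|\Omega(\phi-x)-1\|\leq\frac C{\Delta^2(n+1-i)^2}\,.$$
For the other two kinds of argument, the left side is at most $C|\ep|^2$ by \eqref{region}. Since $\Delta(n+1-i)|\ep|\leq\frac12$, the displayed bound also holds for $\phi=-A-x_i$. For constant $\phi$, we have the bound $C/\Delta^2$.

Choose $\Delta$ with $C/\Delta^2\leq\frac12$. Then
$$\|P_\cO\|\leq4\prod_{k\geq1}(1+k^{-2})^3.$$

If $\phi\neq x_i$, the kernel of $\mathcal K_\phi$ has norm at most $C$. If $\phi=x_i$, the kernel is $(x_i-x)^{-1}$ times a series of norm at most $C$. Integration against $(x_i-x)^{-1}$ sends $x^k$ to $x_i^k$ for $k<0$, and to $0$ for $k\geq0$. It does not increase norms, since $R_i>R_{n+1}$.
\end{proof}

\subsection{Proof of Proposition \ref{coef}}
Let $\la\cO\ra$ be the formal series in $u,v$ obtained by inserting $\cO$ in the sum $\cZ[r_+,r_-]$ and dividing by $\cZ[r_+,r_-]$. For $\cO$ and $\phi$ of level $n<M_0$, we claim that in degrees at most $M_0$,
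\begin{equation}\label{loopeq}
\big\la(y_\lambda(\phi)-1)\,\cO\big\ra=-u\,\mathcal K_\phi\left(r_+(x)\,P_\cO(x)\Big\la\cO\,\frac{y_\mu(-A-x)^2}{y_\lambda(x)}\Big\ra\right).
\end{equation}

Indeed, expand the left side by \eqref{pf}, and sum instead over the partition with the marked box removed. Apart from hook lengths, a box of content $c$ contributes the factor
$$u\,r_+(x)\,P_\cO(x)\,y_\mu(-A-x)^2,\qquad x=\ep c.$$
By \eqref{swap}, the result is minus the sum of the residues of the integrand at the addable boxes. There are no other poles in $|x|\leq R_{n+1}$, because $|x_i|-R_{n+1}>|\ep|$. Equation \eqref{loopeq} is proven. The same equation holds with the roles of $\lambda$ and $\mu$ exchanged.

Let $E(m,d)$ be the supremum of
$$\sum_{i+j=d}\big\|[u^iv^j]\la\cO\ra\big\|$$
over monomials with at most $m$ factors and level at most $M_0-d$. Then $E(m,0)=1$, and $E(0,d)=0$ for $d>0$.

Write a nonempty monomial as $\cO=y^{\pm1}\cO'$. According to the sign,
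$$\la\cO\ra=\la\cO'\ra+\la(y-1)\cO'\ra\qquad\text{or}\qquad\la\cO\ra=\la\cO'\ra-\la(y-1)\cO\ra.$$
Equation \eqref{loopeq} lowers the degree by 1, raises the level by 1, and adds 3 factors in the new variable. By Lemma \ref{norms}, there is an absolute constant $C_0$ with
$$E(m,d)\leq E(m-1,d)+C_0\,E(m+3,d-1).$$
Induction on $d$, and then on $m$, gives $E(m,d)\leq2^m(16C_0)^d$.

Counting zeros and poles, we find
$$2\ep^2|\lambda|=\frac1{2\pi i}\oint_{|x|=4}x^2\,\frac{y_\lambda'(x)}{y_\lambda(x)}\,dx.$$
The degree $d$ part of $\la y_\lambda'(x)/y_\lambda(x)\ra$ is at most $E(2,d)$, by the Cauchy estimate in $\phi$ for $\la y_\lambda(\phi)/y_\lambda(x)\ra$. The same holds for $\mu$. Since
$$\la|\lambda|+|\mu|\ra=\sum_{i,j}(i+j)F_{ij}[r_+,r_-]\,u^iv^j,$$
part (i) follows. After enlarging $K$, equation \eqref{rdef} gives (ii) for $g=0$.

Let $g\geq1$, and let $d=|\lambda|+|\mu|\leq M_0$. The factors of $\dd(\lambda,\mu)$ satisfy
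$$|\s(\ep h)|\leq1,\qquad|\s(A+\ep c)|\geq9,\qquad|\Omega|^{-1}\leq1+|\ep|^2.$$
Hence $|\dd(\lambda,\mu)|\geq1$, and the coefficient contributed by $(\lambda,\mu)$ to \eqref{string} has modulus at most $e^d$. Because
\begin{equation}\label{half}
\prod_{k\geq1}(1-10^{-k})^{-2}<\tfrac32,
\end{equation}
the truncation of $\cZ$ at degree $M_0$ is within $\frac12$ of $1$ for $|u|,|v|\leq\frac1{30}$. Cauchy's estimate for its logarithm proves (ii). \qed

\section{A single charge}

\subsection{Summary}
We return to $\ep=A/N$. The terms of \eqref{exact} with small $l$ are evaluated by the following result.

\begin{Proposition}\label{sector}
Let $\alpha\in\mathbb C$ satisfy $e^{-1}\leq|\alpha|\leq e$. At the point $(u,v)=(\alpha e^{-A/2},\alpha^{-1}e^{-A/2})$,
$$\cZ_N=\big(1+O(e^{-\delta N/8})\big)\exp F^{\leq M}.$$
\end{Proposition}

Suppose first that $g\geq1$. For admissible pairs, $\dd(\lambda,\mu)\geq1$ and
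$$-c(\lambda)-c(\mu)\leq N(|\lambda|+|\mu|)/4.$$
By \eqref{half}, the function $\cZ_N(\alpha z,\alpha^{-1}z)$ is within $\frac12$ of $1$ for $|z|\leq e^{-A/4}/30$. All pairs of degree at most $M$ are admissible. So its logarithm at $z=e^{-A/2}$ differs from $F^{\leq M}$ by at most
$$2\,(30e^{-A/4})^{M+1}\leq2e^{-A(M+1)/8}\leq2e^{-\delta N/8}.$$

For the rest of the Section, $g=0$. Congruences are between power series in $z$, modulo $z^{M+1}$. We will use that $\delta/\ep\leq M+1\leq1/(8\ep)\leq N/80$.

\subsection{Particles and holes}
Encode $R$ by the set
$$S=\{R_i+\rho_i\}\subset\Z+\tfrac{N+1}2.$$
The trivial representation corresponds to $S_0=\{\rho_i\}$. We consider only those $S$ which contain the middle site $\rho_{n_0}\in\{0,\frac12\}$.

The other sites of $S_0$ are {\em hole sites}, and the sites outside $S_0$ are {\em particle sites}. The set $S$ is determined by its holes $I=S_0\setminus S$ and its particles $P=S\setminus S_0$, where $|I|=|P|$. Define the depth and the capped depth of a site $k$ by
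$$t(k)=\big||k|-\tfrac N2\big|\in\tfrac12+\Z_{\geq0},\qquad\bar t(k)=\min\big(t(k),M+\tfrac12\big).$$

Let $m$ be the number of positive particles minus the number of positive holes. Then $\rho_{n_0}$ is the $(n_0+m)$th largest element of $S$, so $R_{n_0+m}=m$. Hence the sets $S$ are in bijection with the triples $(m,\lambda,\mu)$ satisfying
\begin{equation}\label{lengths}
\ell(\lambda)\leq n_0+m-1,\qquad\ell(\mu)\leq N-n_0-m,
\end{equation}
via $R=R(m,\lambda,\mu)$. The total depths of the positive and of the negative elements of $I\cup P$ are
$$|\lambda|+\frac{m^2}2\qquad\text{and}\qquad|\mu|+\frac{m^2}2.$$

Let $\bar t(S)\in\Z$ be the total capped depth of $I\cup P$. Then $\bar t(S)\leq M$ if and only if $|\lambda|+|\mu|+m^2\leq M$, and in that case the two numbers are equal. Every triple with $|\lambda|+|\mu|+m^2\leq M$ satisfies \eqref{lengths}.

\subsection{The function $\tau$}
Let $r_0<1$ be a small absolute constant. For $|z|\leq r_0$ and $|s|\leq1$, let
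$$f(z,s)=F^{\leq M}[r,r](\alpha e^{-s}z,\alpha^{-1}e^sz),\qquad\varphi(z)=\ep\,\frac{\partial f}{\partial s}(z,0).$$
Proposition \ref{coef} gives $|f|\leq C|z|/\ep^2$. Hence, for $|m|\leq M$,
\begin{equation}\label{taylor}
|\varphi(z)|\leq C/\ep,\qquad|f(z,\ep m)-f(z,0)-m\varphi(z)|\leq C|z|m^2.
\end{equation}

Fix $\eta$ on the unit circle. With $z_0$ as in \eqref{zzero}, define
$$w(S)=(\dim_qR)^2e^{-\ep C_2(R)/2},\qquad\omega(S)=\alpha^{|\lambda|-|\mu|}\big(\eta e^{-\varphi(z)}\big)^mz^{\bar t(S)},$$
$$\tau(z)=\sum_Sw(S)\,z_0^{-\bar t(S)}\,\omega(S).$$
Absolute convergence will follow from Lemma \ref{entries}. At $z=z_0$, the constant term of $\tau$ in $\eta$ is exactly the value of $\cZ_N$ in Proposition \ref{sector}.

Since $e^{-A/2}=z_0/\sigma$, Lemma \ref{comp} gives
\begin{equation}\label{cong}
\tau(z)\equiv e^{f(z,0)}\,\vartheta(z),
\end{equation}
where
$$\vartheta=\sum_{|m|\leq M}\vartheta_m,\qquad\vartheta_m(z)=\eta^m\Big(\frac z\sigma\Big)^{m^2}e^{f(z,\ep m)-f(z,0)-m\varphi(z)}.$$
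We choose $r_0$ small enough that, by \eqref{taylor},
\begin{equation}\label{theta}
|\vartheta_m|\leq(8\sigma)^{-m^2},\qquad|\vartheta-1|\leq\tfrac12
\end{equation}
on $|z|\leq r_0$. Here we have used $\sigma\geq1$.

\subsection{The determinant}
For a hole site $j$, let
$$L_j(k)=\prod_{i\in S_0,\ i\neq j}\frac{\s(\ep(k-i))}{\s(\ep(j-i))}\,.$$
The numerator of $\dim_qR$ is a Vandermonde determinant. Passing to the Lagrange basis for the nodes $S_0$ gives
$$\dim_qR=\pm\det\big(L_j(k)\big)_{k\in P,\,j\in I}.$$

Let $S_{jk}$ be the set with the single hole $j$ and the single particle $k$. Define matrices
$$\sU_{kj}=L_j(k)\,e^{-\ep(k^2-j^2)/4}\,z_0^{-(\bar t(j)+\bar t(k))/2},\qquad\sV_{jk}(z)=\sU_{kj}\,\omega(S_{jk}).$$
After choosing square roots of $z$ and $\alpha$, the weight $\omega(S)$ is a product over the sites of $I\cup P$. Therefore
\begin{equation}\label{det}
\tau=\sum_{I,P}\det\sV_{IP}\,\det\sU_{PI}=\det(1+\sV\sU).
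\end{equation}

\begin{Lemma}\label{entries}
We have $|\sU_{kj}|\leq e^{C/\ep}e^{-3t(j)-3t(k)}$.
\end{Lemma}

\begin{proof}
Replacing $k$ by $-k$ changes $|L_j(k)|$ only through the factor $1/|\s(\ep(k-j))|$. We may therefore assume that $j$ and $k$ have the same sign. Let $x=t(k)$ and $y=t(j)$, with capped values $\bar x$ and $\bar y$. Then $S_{jk}$ corresponds to a hook with arm $x-\frac12$ and leg $y-\frac12$, and
$$w(S_{jk})=z_0^{x+y}\prod_\square\frac{\s(A+\ep c_\square)^2\,e^{-\ep c_\square}}{\s(A)^2\,\s(\ep h_\square)^2}\,.$$

Match the contents $\pm i$ with the hook lengths $i$ in the arm and the leg. Let $\beta=1-2/p\geq\frac13$. By \eqref{ts} and subadditivity, the factors for the contents $i$, $-i$, and $0$ are at most
$$9\Big(1+\frac1{\ep i}\Big)^2,\qquad e^{\beta\ep i}\Big(1+\frac1{\ep i}\Big)^2,\qquad\Big(1+\frac1\ep\Big)^2$$
respectively. Comparison with a binomial coefficient gives
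$$\prod_{i\leq n}\Big(1+\frac1{\ep i}\Big)\leq2^{n+1+1/\ep}.$$
Hence
$$w(S_{jk})\leq e^{C/\ep}(36z_0)^{x+y}e^{\beta\ep y^2/2}.$$

Since $y+\bar y\leq3N/4$, we have $\ep y^2/2\leq1/\ep+\frac38A(y-\bar y)$. Also, $z_0\leq A^2e^{-\beta A/2}$. Together, these bounds yield
$$\sU_{kj}^2=w(S_{jk})\,z_0^{-\bar x-\bar y}\leq e^{C/\ep}\,36^{\bar x+\bar y}\big(36A^2e^{-A/24}\big)^{x-\bar x+y-\bar y}.$$
For $A_0$ large, the last base is at most $e^{-6}$. The Lemma follows, because $\bar x+\bar y\leq1/\ep$.
\end{proof}

From now on, the norm of a matrix is the sum of the moduli of its entries. By \eqref{taylor},
$$|\omega(S_{jk})|\leq e^{C/\ep}e^{t(j)+t(k)}.$$
Hence $\sV$ is holomorphic on $|z|\leq r_0$, vanishes at $0$, and
\begin{equation}\label{uv}
\|\sU\|,\ \|\sV\|\leq e^{C/\ep}.
\end{equation}

\subsection{The resolvent}
Near $z=0$, let $\Gamma=(1+\sV\sU)^{-1}\sV$, so that
$$(1+\sV\sU)^{-1}=1-\Gamma\sU.$$
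We express $\Gamma$ through ratios of characteristic polynomials, as in \cite{BOS}. Let
$$\Pi_S(X)=\frac{\prod_{k\in P}\s(X-\ep k)}{\prod_{j\in I}\s(X-\ep j)}\,.$$
Define $\sG(X,X')=\sum_{d\leq M}\sG_d(X,X')\,z^d$ by
$$\tau\,\sG(X,X')\equiv\sum_{\bar t(S)\leq M}w(S)\,z_0^{-\bar t(S)}\,\omega(S)\,\frac{\Pi_S(X)}{\Pi_S(X')}\,.$$

Differentiating \eqref{det} in the entry $\sU_{kj}$, with $\sV$ held fixed, gives
$$\tau\,\Gamma_{jk}=\sum_{I\not\ni j,\ P\not\ni k}\det\sV_{I\cup j,P\cup k}\,\det\sU_{PI},$$
where $j$ and $k$ are placed last. Up to scaling of rows and columns, $\sV$ is the Cauchy matrix $1/\s(\ep(k-j))$. Therefore
$$\det\sV_{I\cup j,P\cup k}=\sV_{jk}\,\det\sV_{IP}\,\frac{\Pi_S(\ep k)}{\Pi_S(\ep j)}\,.$$
The last ratio vanishes if $j\in I$ or $k\in P$. We conclude
\begin{equation}\label{gamma}
\Gamma_{jk}\equiv\sV_{jk}\,\sG(\ep k,\ep j).
\end{equation}

\begin{Lemma}\label{res}
For $d\leq M$, every particle site $k$, and every hole site $j$,
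$$|\sG_d(\ep k,\ep j)|\leq e^{C/\ep}.$$
\end{Lemma}

\begin{proof}
We first bound $\sG_d(X,X')$ for $X$ and $X'$ in the region
$$\cD=\big\{\,|\operatorname{Im}X|\leq3,\ \ |X-\tfrac A2|\geq3,\ \ |X+\tfrac A2|\geq3\,\big\}.$$
Let $\psi(W)=\s(W-\frac\ep2)/\s(W+\frac\ep2)$, and let $\Pi_m$ be the function $\Pi_S$ for the triple $(m,\emptyset,\emptyset)$. Adding a box moves one element of $S$ by one step, so
$$\Pi_S(X)=\Pi_m(X)\,\frac{\prod_{\square\in\lambda}\psi(X-\frac A2-\ep m-\ep c_\square)}{\prod_{\square\in\mu}\psi(X+\frac A2-\ep m+\ep c_\square)}\,.$$

Let $|m|\leq M$. Both $\Pi_m$ and $1/\Pi_m$ are products of $|m|$ ratios $\s(W\pm A)/\s(W)$, with $W$ in the region \eqref{region}. By \eqref{add},
\begin{equation}\label{pim}
|\Pi_m(X)/\Pi_m(X')|\leq(C\sigma)^{|m|}.
\end{equation}

The remaining factors of $\Pi_S(X)/\Pi_S(X')$ change the box weights from $r$ to $r(1+\ep b_\pm)$. Here $b_\pm$ are holomorphic on $|x|<2$, and $|b_\pm|\leq C$ by the bound on $\s'/\s$. For $|\xi|\leq1$, consider
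$$f_m(z;\xi)=F^{\leq M}\big[r(1+\xi b_+),\,r(1+\xi b_-)\big](\alpha e^{-\ep m}z,\alpha^{-1}e^{\ep m}z).$$
If $r_0$ is small enough, Proposition \ref{coef} bounds $f_m$ by $C/\ep^2$ on $|z|\leq r_0$. The Schwarz lemma in $\xi$ then gives
\begin{equation}\label{schw}
|f_m(z;\ep)-f_m(z;0)|\leq C/\ep.
\end{equation}
Since $f_m(z;0)=f(z,\ep m)$, the calculation leading to \eqref{cong} yields
$$\sG(X,X')\equiv\frac1\vartheta\sum_{|m|\leq M}\vartheta_m\,\frac{\Pi_m(X)}{\Pi_m(X')}\,e^{f_m(z;\ep)-f_m(z;0)}.$$
By \eqref{theta}, \eqref{pim}, and \eqref{schw}, the right side is holomorphic and bounded by $e^{C/\ep}$ on $|z|\leq r_0$. As $r_0^{-M}\leq e^{C/\ep}$, we obtain
$$|\sG_d|\leq e^{C/\ep}\quad\text{on }\cD\times\cD.$$

Next, fix $X'\in\cD$ and suppose $\ep k\notin\cD$, say $|\ep k-\frac A2|<3$. In the disc $|X-\frac A2|\leq3$, the poles of $\sG_d(X,X')$ are simple and lie at hole sites of depth less than $M$. They are removed by multiplying by
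$$\prod_{i=1}^M\big(X-\tfrac A2+\ep(i-\tfrac12)\big).$$
This polynomial has modulus at most $4^M$ on the boundary circle, which lies in $\cD$. It has modulus at least $\ep^MM!$ at $X=\ep k$. By the maximum principle, passing from $\cD$ to $\ep k$ costs a factor of at most
$$\frac{(4/\ep)^M}{M!}\leq e^{4/\ep}.$$
The disc about $-\frac A2$ is treated in the same way.

Finally, repeat the argument in $X'$. Now the poles lie at particle sites, and we evaluate at a hole site.
\end{proof}

\subsection{Proof of Proposition \ref{sector}}
Let $\widetilde\Gamma_{jk}=\sV_{jk}\,\sG(\ep k,\ep j)$. By \eqref{uv} and Lemma \ref{res}, the matrix
$$\mathsf E(z)=(1+\sV\sU)(1-\widetilde\Gamma\sU)-1$$
is holomorphic on $|z|\leq r_0$, with norm at most $e^{C/\ep}$. By \eqref{gamma}, it vanishes to order $M+1$ at $0$. The Schwarz lemma gives
$$\|\mathsf E(z)\|\leq e^{C/\ep}\,(|z|/r_0)^{\delta/\ep}.$$
Hence there is an absolute constant $r_1>0$ for which $\|\mathsf E\|<1$ on $|z|\leq r_1$. The finite matrix $1+\sV\sU$ is invertible there, so
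$$\tau(z)\neq0\qquad\text{for }|z|\leq r_1.$$

On the same disc, $\log|\tau|\leq\|\sV\sU\|\leq e^{C/\ep}$, and $\tau(0)=1$. By the Borel-Carath\'eodory inequality, the function
$$\log\tau(z)-f(z,0)-\log\vartheta(z)$$
is bounded by $e^{C/\ep}$ on $|z|\leq r_1/2$. By \eqref{cong}, it vanishes to order $M+1$. For $A_0$ large, \eqref{zzero} shows that its modulus at $z_0$ is at most
$$e^{C/\ep}\,(2z_0/r_1)^{\delta/\ep}\leq e^{-\delta A/8\ep}=e^{-\delta N/8}.$$
Therefore, uniformly in $\eta$,
$$\tau(z_0)=e^{f(z_0,0)}\big(\vartheta(z_0)+O(e^{-\delta N/8})\big).$$
We average over $\eta$. The constant term of $\vartheta$ is $1$, and $f(z_0,0)$ is the required value of $F^{\leq M}$ by \eqref{rdef}. \qed

\section{Summation over charges and genera}

\subsection{Proof of Theorem \ref{main}}
Let $T_l$ be the $l$th term of the sum in the Theorem, and let
$$\Phi(s)=F^{\leq M}(Qe^{-s},\overline Qe^s).$$
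Proposition \ref{coef} gives $|\Phi|\leq Cz_0/\ep^2$ for $|s|\leq1$. Since the coefficients $F_{ij}=F_{ji}$ are real, $\Phi(-s)=\overline{\Phi(s)}$ for real $s$. Hence $\Phi(0)$ is real, $\Phi'(0)$ is imaginary, and
$$\operatorname{Re}\Phi(\ep l)-\Phi(0)\leq Cz_0l^2\qquad(|l|\leq M).$$
For $A_0$ large, we conclude
$$T_0\geq e^{-1/\ep^2},\qquad|T_l|\leq e^{-Al^2/4}\,T_0,\qquad\Big|\sum_{|l|\leq M}T_l\Big|\geq\frac{T_0}2.$$

Apply Proposition \ref{sector} with $\alpha=e^{i\theta-\ep l}$. The terms of \eqref{exact} with $|l|\leq M$ sum to
$$\sum_{|l|\leq M}T_l+O(e^{-\delta N/8})\,T_0.$$
By Lemma \ref{tail}, the other terms contribute at most
$$3\exp\Big(\frac{C-A\delta^2/4}{\ep^2}\Big)\leq e^{-A\delta^2/8\ep^2}\,T_0\leq e^{-\delta N/8}\,T_0.$$
The Theorem holds with $\kappa=\delta/8$. \qed

\subsection{Proof of Theorem \ref{genus}}
Let $d=i+j$. The function $\ep^2F_{ij}$ is holomorphic on $0<|\ep|\leq\delta_0/d$, and is bounded there by Proposition \ref{coef}. So it extends across $0$. It is even, since \eqref{string} is unchanged when $\ep$ is negated and both partitions are transposed. Therefore
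$$F_{ij}=\sum_{\gamma\geq0}\ep^{2\gamma-2}F_{\gamma,ij},\qquad\sum_{i+j=d}|F_{\gamma,ij}|\leq(K\sigma)^d\Big(\frac d{2\delta}\Big)^{2\gamma}.$$
Let $\varrho=1/(2eK)$. Every $F_\gamma$ converges on $|u|,|v|\leq\varrho/\sigma$. By \eqref{zzero}, we may assume $ez_0\leq\varrho$, so this polydisc contains the points of Theorem \ref{main}.

Consider the degree $d$ part of $F^{\leq M}-\sum_{\gamma<k}\ep^{2\gamma-2}F_\gamma$. For $d\leq M$, it consists of the terms with $\gamma\geq k$, and $\ep d/\delta\leq1$. For $d>M$, it consists of the terms with $\gamma<k$, and $\ep d/\delta>1$. In both cases, its modulus is at most
$$2\,\ep^{-2}\Big(\frac{\ep d}\delta\Big)^{2k}(2e)^{-d}.$$
The estimate follows by summing over $d$, using $d^{2k}\leq(2k)!\,e^d$. \qed

\subsection{Proof of Theorem \ref{grosstaylor}}
We may assume $k\geq2$. The functions
$$\Phi_\gamma(u,s)=F_\gamma(ue^{-s},ue^s)$$
are even in $s$ and holomorphic for $|s|\leq1$, $\sigma|u|\leq\varrho/e$. The second derivative $b(u)=\partial_s^2\Phi_0(u,0)$ satisfies $|b(u)|\leq C\sigma|u|$. Expand
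$$\exp\sum_\gamma\ep^{2\gamma-2}\big(\Phi_\gamma(u,\ep l)-\Phi_\gamma(u,0)\big)=e^{b(u)l^2/2}\sum_{n\geq0}\ep^{2n}P_n(u,l).$$
Here $P_0=1$, and each $P_n$ is a polynomial in $l$ with coefficients holomorphic in $u$. The sums
$$\Theta_n(u)=\sum_{l\in\Z}u^{l^2}e^{b(u)l^2/2}P_n(u,l)$$
are holomorphic for $\sigma|u|$ below an absolute constant, and we may assume $|\Theta_0-1|\leq\frac12$ there. By \eqref{gt},
$$\sum_\gamma\ep^{2\gamma-2}\mathcal F_\gamma=\sum_\gamma\ep^{2\gamma-2}\Phi_\gamma(u,0)+\log\sum_n\ep^{2n}\Theta_n .$$
So all the $\mathcal F_\gamma$ converge on that disc, which contains $e^{-A/2}$ by \eqref{zzero}.

Now set $u=e^{-A/2}$. In Theorem \ref{main}, the terms with $|l|>\log N$ are negligible to all orders, since $|T_l|\leq e^{-Al^2/4}T_0$. For the other terms, Theorem \ref{genus} and Taylor's formula give
$$T_l=\exp\Big(\sum_{\gamma<k}\ep^{2\gamma-2}\Phi_\gamma(u,0)\Big)\,u^{l^2}e^{b(u)l^2/2}\Big(\sum_{n<k-1}\ep^{2n}P_n(u,l)+\text{error}\Big).$$
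The error is at most $\ep^{2k-2}$ times a polynomial in $|l|$ independent of $N$. Summing over $l$ and taking the logarithm proves the Theorem. \qed

\begin{thebibliography}{99}

\bibitem{AOSV} M. Aganagic, H. Ooguri, N. Saulina, and C. Vafa, {\em Black holes, $q$-deformed 2d Yang-Mills, and non-perturbative topological strings}, Nucl. Phys. B {\bf 715} (2005).

\bibitem{ABMS} X. Arsiwalla, R. Boels, M. Mari\~no, and A. Sinkovics, {\em Phase transitions in $q$-deformed 2d Yang-Mills theory and topological strings}, Phys. Rev. D {\bf 73} (2006).

\bibitem{BGG} A. Borodin, V. Gorin, and A. Guionnet, {\em Gaussian asymptotics of discrete $\beta$-ensembles}, Publ. Math. IH\'ES {\bf 125} (2017).

\bibitem{BOS} A. Borodin, G. Olshanski, and E. Strahov, {\em Giambelli compatible point processes}, Adv. in Appl. Math. {\bf 37} (2006).

\bibitem{BS} A. Boutet de Monvel and M. Shcherbina, {\em On free energy in two-dimensional $U(n)$-gauge field theory on the sphere}, Theor. Math. Phys. {\bf 115} (1998).

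\bibitem{BP} J. Bryan and R. Pandharipande, {\em The local Gromov-Witten theory of curves}, J. Amer. Math. Soc. {\bf 21} (2008).

\bibitem{CCG} N. Caporaso, M. Cirafici, L. Griguolo, S. Pasquetti, D. Seminara, and R. Szabo, {\em Topological strings and large $N$ phase transitions I, II}, J. High Energy Phys. (2006).

\bibitem{CMR} S. Cordes, G. Moore, and S. Ramgoolam, {\em Large $N$ 2D Yang-Mills theory and topological string theory}, Comm. Math. Phys. {\bf 185} (1997).

\bibitem{DK} M. Douglas and V. Kazakov, {\em Large $N$ phase transition in continuum QCD$_2$}, Phys. Lett. B {\bf 319} (1993).

\bibitem{GGN} I. Goulden, M. Guay-Paquet, and J. Novak, {\em Monotone Hurwitz numbers and the HCIZ integral}, Ann. Math. Blaise Pascal {\bf 21} (2014).

\bibitem{GT} D. Gross and W. Taylor, {\em Two-dimensional QCD is a string theory}, Nucl. Phys. B {\bf 400} (1993); {\em Twists and Wilson loops in the string theory of two-dimensional QCD}, Nucl. Phys. B {\bf 403} (1993).

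\bibitem{JM} D. Jafferis and J. Marsano, {\em A DK phase transition in $q$-deformed Yang-Mills on $S^2$ and topological strings}, hep-th/0509004.

\bibitem{Ker} S. Kerov, {\em A $q$-analog of the hook walk algorithm for random Young tableaux}, J. Algebraic Combin. {\bf 2} (1993).

\bibitem{LeM} T. Lemoine and M. Ma\"{\i}da, {\em Gaussian measure on the dual of $U(N)$, random partitions, and topological expansion of the partition function}, Ann. Probab. (2025).

\bibitem{LM} T. L\'evy and M. Ma\"{\i}da, {\em On the Douglas-Kazakov phase transition}, ESAIM Proc. Surveys {\bf 51} (2015).

\bibitem{LW} K. Liechty and D. Wang, {\em Nonintersecting Brownian motions on the unit circle}, Ann. Probab. {\bf 44} (2016).

\bibitem{Mag} M. Magee, {\em Random unitary representations of surface groups I: asymptotic expansions}, Comm. Math. Phys. {\bf 391} (2022).

\bibitem{Nek} N. Nekrasov, {\em BPS/CFT correspondence: non-perturbative Dyson-Schwinger equations and $qq$-characters}, J. High Energy Phys. (2016).

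\bibitem{NO} N. Nekrasov and A. Okounkov, {\em Seiberg-Witten theory and random partitions}, in The unity of mathematics, Progr. Math. {\bf 244}, Birkh\"auser, 2006.

\bibitem{N1} J. Novak, {\em On the complex asymptotics of the HCIZ and BGW integrals}, preprint, 2020.

\bibitem{N2} J. Novak, {\em On the 2D Yang-Mills/Hurwitz correspondence}, preprint, 2024.

\bibitem{OSV} H. Ooguri, A. Strominger, and C. Vafa, {\em Black hole attractors and the topological string}, Phys. Rev. D {\bf 70} (2004).

\bibitem{Ru} D. Ruelle, {\em Statistical mechanics: rigorous results}, Benjamin, 1969.

\bibitem{Tay} W. Taylor, {\em Counting strings and phase transitions in 2D QCD}, preprint, 1994.

\bibitem{V} C. Vafa, {\em Two dimensional Yang-Mills, black holes and topological strings}, hep-th/0406058.

\end{thebibliography}

\end{document}
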